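# The inviscid Burgers equation driven by space-time white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** The equation $\partial_tu+u\partial_xu=\xi$, with $\xi$ a space-time white noise, is scale invariant and has no small parameter. We prove that its entropy solutions with mollified noise converge, without renormalisation, to a limit that does not depend on the mollifier. The same process is the vanishing viscosity limit of the classical stochastic Burgers equation. On the circle all solutions coincide after a finite random time. Hence there is a unique invariant measure, and it attracts all initial data exponentially fast in total variation. This measure is not Gaussian. We also prove well-posedness and exponential ergodicity with fractional dissipation of any order $\alpha<1$, and we remove the small-scale cutoff in the variational problem of Otto and Palmieri.

## 1. Introduction

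Let $\xi$ be space-time white noise and $\Lambda=(-\partial_x^2)^{1/2}$. We study
$$\partial_tu+u\,\partial_xu=-\nu\Lambda^\alpha u+\xi .\tag{1}$$
Under $u\mapsto u(\lambda t,\lambda x)$ the terms $\partial_tu$, $u\partial_xu$ and $\xi$ scale alike. The dissipation dominates at small scales only if $\nu>0$ and $\alpha>1$. Otherwise the nonlinearity is not a perturbation, and the subcritical theories of singular SPDEs do not apply.

### Previous results

For $\alpha=2$, equation (1) was solved in [BCJ, DDT], and exponential ergodicity was proved in [GoM]. For $3/2<\alpha<2$, with Dirichlet conditions and multiplicative noise, Brzeźniak and Debbi [BD] proved well-posedness. Brzeźniak, Debbi and Goldys [BDG] then proved unique ergodicity and convergence in total variation. Recent work [Ji, ZLY] treats rougher noises, always with $\alpha>1$. For $\nu=0$, the ergodic theory of [EKMS, DV] requires a force that is a regular function of $x$.

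The variational problem behind the inviscid equation has been studied with a cutoff. Dembin, Elboim and Peled [DEP] bounded its fluctuations. Otto, Palmieri and Wagner [OPW] proved tightness of its minimisers. Otto and Palmieri [OP] showed that the optimal action per unit length at mesh $1/N$ is $a^*\log N+O(1)$. They left open whether the cutoff can be removed. We know of no earlier construction of solutions of (1) for $\nu=0$ or for $\alpha<1$.

### Results

Space is $\mathbb R$ or $\mathbb T=\mathbb R/\mathbb Z$. On $\mathbb T$ we regard all objects as periodic on $\mathbb R$, and we remove the spatial means of $\xi$ and $u$. A random Galilean transformation restores them. The state space on $\mathbb T$ is
$$\mathcal X=\{\partial_xh:h\in C(\mathbb T)\},\qquad \|\partial_xh\|=\operatorname{osc}h=\max h-\min h .$$

Let $\rho$ be a smooth, compactly supported probability density. Put $\xi^\varepsilon=\rho_\varepsilon*_x\xi$ and $\xi^0=\xi$. For a path $\gamma$ on $[s,t]$ define
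$$W^\varepsilon(\gamma)=\int_s^t\!\!\int_0^{\gamma(r)}\xi^\varepsilon,\qquad A^\varepsilon(\gamma)=\frac12\int_s^t\dot\gamma^2+W^\varepsilon(\gamma)-c_\varepsilon(t-s).$$
For $\varepsilon>0$ let $L^\varepsilon(s,x;t,y)$ be the minimum of $A^\varepsilon$ over $H^1$ paths from $(s,x)$ to $(t,y)$. The constant $c_\varepsilon$ is fixed by $\mathbb EL^\varepsilon(0,0;1,0)=0$. For $\nu=0$, the entropy solution with noise $\xi^\varepsilon$ and datum $\partial_xh_0$ is $u^\varepsilon=\partial_yh^\varepsilon$, where
$$h^\varepsilon(t,y)=\min_x\{h_0(x)+L^\varepsilon(0,x;t,y)\}$$
(see [EKMS]). The constant $c_\varepsilon$ does not affect $u^\varepsilon$.

**Theorem 1 (construction).** *On $\mathbb R$ and on $\mathbb T$, $L^\varepsilon$ converges in probability, locally uniformly on $\{s<t\}$, to a limit $\mathcal L$ that does not depend on $\rho$. Let $h_0$ be continuous, and periodic (on $\mathbb T$) or of at most linear growth (on $\mathbb R$). Then*
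$$h^\varepsilon(t,y)\to h(t,y)=\min_x\{h_0(x)+\mathcal L(0,x;t,y)\}$$
*in probability, locally uniformly. Hence $u^\varepsilon\to u=\partial_yh$. On $\mathbb R$ there is $a_*>0$ such that, for each $\lambda>0$ and as processes,*
$$\lambda^{-1}\mathcal L(\lambda s,\lambda x;\lambda t,\lambda y)\overset{d}{=}\mathcal L(s,x;t,y)-a_*(t-s)\log\lambda .$$

**Theorem 2 (other regularisations).**

*(a) Let $u_\nu$ be the classical mild solution of (1) on $\mathbb T$ with $\alpha=2$ and datum in $L^2$. For each $t>0$, $u_\nu(t)\to u(t)$ in $\mathcal X$ in probability as $\nu\to0$.*

*(b) On $\mathbb R$, let $E_n$ be the minimum of $\frac12\int_0^1\dot\gamma^2+W^0(\gamma)$ over piecewise linear paths of mesh $2^{-n}$ with $\gamma(0)=\gamma(1)=0$. Up to sign and scaling this is the problem of [OP]. Then $E_n-\mathbb EE_n\to\mathcal L(0,0;1,0)$ in probability, and the minimisers converge uniformly in probability.*

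**Theorem 3 (finite-time synchronisation).** *Let $\nu=0$, on $\mathbb T$. There is a random time $\sigma$, with $\mathbb P(\sigma>t)\le Ce^{-ct}$, after which the solutions from all data in $\mathcal X$ coincide. There is a unique invariant probability measure $\mu$, and*
$$\sup_{u_0\in\mathcal X}\|\operatorname{Law}u(t)-\mu\|_{TV}\le Ce^{-ct}.$$
*The measure $\mu$ has full support and $\mu(\|u\|>H)\le Ce^{-cH^3}$. In particular, no nonzero continuous linear functional is Gaussian under $\mu$.*

**Theorem 4 (supercritical dissipation).** *Let $\nu>0$ and $0<\alpha<1$, on $\mathbb T$. For every $u_0\in\mathcal X$, the solutions of (1) with noise $\xi^\varepsilon$ converge in probability in $C([0,\infty);\mathcal X)$. The limit does not depend on $\rho$. It is a Markov process with a unique invariant probability measure. There is a stationary solution $u_*$ such that*
$$\sup_{u_0\in\mathcal X}\|u(t)-u_*(t)\|\le Xe^{-c_\alpha\nu t}\qquad(t\ge1),$$
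*where $c_\alpha>0$ and $X$ has moments of all orders. For $t>0$, $u(t)$ is the derivative of a function that is Hölder continuous of every order below one. This last statement also holds for $\nu=0$.*

We do not treat the borderline case $\alpha=1$, $\nu>0$, or multiplicative noise, and we obtain no rate in $\varepsilon$.

### Method

Section 2 gives tightness, using the shear argument of [DEHP] and the Maurey–Pisier inequality [Pi]. The main difficulty is uniqueness of the limit, proved in Section 3. Two subsequential limits differ by at most $C_*(t-s)$, with an optimal deterministic constant $C_*$. If this bound is not an identity, local Cameron–Martin shifts force every geodesic through a positive density of segments where it is strict. This contradicts optimality. The strategy is adapted from Gwynne and Miller's work on the Liouville quantum gravity metric [GM1]. The successive elimination of intervals in Section 6 is inspired by [GM2].

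## 2. Uniform estimates

For $e=(s,x;t,y)$ write
$$\tau=\tau(e)=t-s,\qquad Q(e)=\frac{(y-x)^2}{2\tau},\qquad w(e)=1+|x|+|y|.$$
We identify $e$ with the straight segment $r\mapsto e(r)$. A *box* is the set of segments with fixed times $s<t$ whose two endpoints range over given intervals of length $t-s$.

Put $\|X\|_*=\sup_{p\ge1}\|X\|_{L^p}/p$. This norm measures exponential tails. Taking a maximum of $N$ variables costs a factor $C\log(2+N)$.

The law of $\xi$ is invariant under translations, time reversal and the shears $\xi(t,x+\varphi(t))$. The dilation $\ell\xi(\ell t,\ell x)$ changes only the period. Constants in this section do not depend on $\varepsilon$, $\rho$ or the period. For deterministic paths and $\varepsilon\ge0$,
$$\operatorname{Var}\big(W^\varepsilon(\gamma)-W^\varepsilon(\tilde\gamma)\big)\le\int|\gamma-\tilde\gamma| .\tag{2}$$

**Definition 2.1.** Fix $\varepsilon\ge0$ and write $W=W^\varepsilon$. Let times range over $[0,1]$, its dyadic rationals, or a dyadic grid in it. A *random action* is a random function $L(e)$ that is continuous in $(x,y)$, and in all variables if all times are allowed. On $\mathbb T$ it is invariant under simultaneous integer shifts of $x$ and $y$. We require:

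- **(A1)** $L(s,x;t,y)=\min_z\{L(s,x;r,z)+L(r,z;t,y)\}$ for $s<r<t$.
- **(A2)** The restrictions of $(\xi,L)$ to non-overlapping time intervals are independent.
- **(A3)** The mean of $R=L-Q-W$ is a function $a(\tau)$ with $a(1)=0$, and $\|\sup_{\rm box}|R-a(\tau)|\|_*\le C\tau$ for every box.

**Proposition 2.2.** *$L^\varepsilon$ is a random action, with a universal constant in (A3).*

*Proof.* Let $B(t,x)=\int_0^t\int_0^x\xi^\varepsilon$. Then $W$ is defined for all $H^1$ paths at once by
$$W(\gamma)=\big[B(r,\gamma(r))\big]_s^t-\int_s^t\partial_xB(r,\gamma)\,\dot\gamma\,dr .$$
For fixed $\varepsilon$ we have $|\partial_xB|\le X(1+|x|)^{1/2}$, where $X$ has all moments. So minimisers exist and their norms have all moments. Properties (A1) and (A2) are clear.

We have $A^\varepsilon(\gamma\wedge\tilde\gamma)+A^\varepsilon(\gamma\vee\tilde\gamma)=A^\varepsilon(\gamma)+A^\varepsilon(\tilde\gamma)$. Therefore there is a leftmost minimiser $\gamma_e$, and it is nondecreasing in both endpoints. Moreover, with the times fixed and suppressed,
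$$L(x,y)+L(x',y')\le L(x,y')+L(x',y)\qquad(x\le x',\ y\le y').\tag{3}$$
By the symmetries, $\mathbb ER(e)$ depends only on $\tau$, and it suffices to prove (A3) for $s=0$, $t=1$ and $(x,y)\in[0,1]^2$.

*Step 1.* Let $\xi'$ be an independent copy of $\xi$, and let $\xi_\theta=\xi\cos\theta+\xi'\sin\theta$. The map $\theta\mapsto L(e;\xi_\theta)$ is Lipschitz, with derivative $W(\gamma_e(\xi_\theta);\partial_\theta\xi_\theta)$ almost everywhere. The pair $(\xi_\theta,\partial_\theta\xi_\theta)$ has the law of $(\xi,\xi')$. Integrating over $[0,\pi/2]$ and using Jensen's inequality gives, for any countable family $E$ of segments,
$$\Big\|\sup_{e\in E}|L(e)-\mathbb EL(e)|\Big\|_p\le\frac\pi2\Big\|\sup_{e\in E}|W(\gamma_e;\xi')|\Big\|_p.\tag{4}$$

*Step 2.* Let $X_p=\sup_r\|\gamma_{0,0}(r)\|_p<\infty$. By (2) and (4), $\|L(0,0)\|_p\le C\sqrt{pX_p}$. Take $\varphi(t)=\pm(t\wedge r-tr)$, so that $\int\dot\gamma\dot\varphi=\pm\gamma(r)$ for $\gamma\in H^1_0$. The value of $L(0,0)$ for the noise sheared by $\varphi$ is
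$$F(\varphi)=\min_{\gamma\in H_0^1}\Big\{A^\varepsilon(\gamma)-\int\dot\gamma\dot\varphi\Big\}+\frac12\int\dot\varphi^2-W(\varphi).$$
Testing with $\gamma_{0,0}$ gives
$$\pm\gamma_{0,0}(r)\le L(0,0)-F(\varphi)+\tfrac12\textstyle\int\dot\varphi^2-W(\varphi).\tag{5}$$
Since $F(\varphi)$ has the law of $L(0,0)$, we get $X_p\le C\sqrt{pX_p}+C\sqrt p$. Thus $X_p\le Cp$. By translation, $S=\int(|\gamma_{0,0}|+|\gamma_{1,1}|)$ satisfies $\|S\|_*\le C$.

*Step 3.* Along an edge of $[0,1]^2$, the paths $\gamma_e$ are totally ordered and lie between $\gamma_{0,0}$ and $\gamma_{1,1}$. Condition on $\xi$. By (2), the Gaussian process $W(\gamma_e;\xi')$ has variance at most $S$. Its increments have variance at most $|\int\gamma_e-\int\gamma_{e'}|$, and $\int\gamma_e$ ranges over an interval of length at most $S$. By Dudley's bound and Gaussian concentration, its supremum has conditional $L^p$ norm at most $C\sqrt{pS}$.

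So (4) bounds $\|\sup|L|\|_*$ on the boundary of the square. In the interior, (3) gives
$$L(0,y)+L(x,1)-L(0,1)\le L(x,y)\le L(0,y)+L(x,0)-L(0,0).$$
Finally, $\|\sup_{[0,1]^2}|Q+W|\|_*\le C$ by (2). ∎

### Frames

A *frame* is a segment $b=(t_0,x_0;t_0+\ell,x_1)$ with $\ell=2^{-k}$. Its box has endpoints in $[x_0,x_0+\ell]$ and $[x_1,x_1+\ell]$. It defines coordinates
$$\Phi(t,x)=(t_0+\ell t,\ x_0+(x_1-x_0)t+\ell x).$$
Let $W^b$ be the functional $W$ for the noise $\ell\,\xi^\varepsilon\circ\Phi$, and put
$$R^b(e)=\ell^{-1}\big(R(\Phi e)-a(\ell)\tau(e)\big),\qquad L^b=Q+W^b+R^b .$$
The difference $\ell L^b(e)-L(\Phi e)$ has the form $F(t,y)-F(s,x)$. Hence $L^b$ is again a random action, and $\Phi$ maps its minimisers to those of $L$. When $L=L^\varepsilon$, $L^b$ is the mollified action of the white noise $\ell\,\xi\circ\Phi$, with parameter $\varepsilon/\ell$.

**Lemma 2.3.** *Let $L$ be a random action and $\beta\in[\frac12,1)$. For each frame $b$ there is $K_b\ge1$, determined by $(\xi,L)$ on the time interval of $b$, with $\|K_b\|_*\le C_\beta$ and the following properties. For all $e=(s,x;t,y)$ and $e'=(s,x';t,y')$,*
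$$|R^b(e)|+|W^b(e)|\le K_b\tau^{1/4}w(e),\tag{6}$$
$$|R^b(e)|\le K_b\tau^\beta w(e),\qquad |W^b(e)-W^b(e')|\le K_b(\tau d)^{\beta/2}\big(w(e)+w(e')\big),\tag{7}$$
*where $d=|x-x'|+|y-y'|$.*

*Proof.* We may take $b=(0,0;1,0)$. First fix $s<t$. The region $w\le2^j$ is covered by $C4^j\tau^{-2}$ boxes. Summing over $j$ in (A3) gives
$$\Big\|\sup_{x,y}|R-a(\tau)|/w\Big\|_*\le C\tau\log(2/\tau).\tag{8}$$
The Gaussian field $\tau^{-1/2}W(s,x;t,y)$ vanishes at the origin, and its increments have variance at most $d$. Gaussian chaining therefore gives both bounds on $W$ for these fixed times, with $\tau^{1/2}$ as the power of $\tau$.

Next, $|a(2\tau)-2a(\tau)|\le C\tau$. To see this, rescale $\tau$ to $1$. By (A1) and the bounds just proved,
$$L(0,0;2,0)-2a(1)=\min_z\{z^2+O(K(1+|z|))\}$$
with $\|K\|_*\le C$, and we take expectations. It follows that $|a(2^{-k})|\le Ck2^{-k}$.

Call a time interval *standard* if it has length $2^{-k}$ and starts in $2^{-k-1}\mathbb Z$. Take the maximum over the $O(2^k)$ standard intervals of each length and sum over $k$. This proves the lemma for standard intervals.

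A general interval is a union of dyadic intervals, at most two of each length. For non-dyadic times we use continuity. Along a straight line, $W$ is additive and $R$ is subadditive. This gives the bounds on $W$ and the upper bound on $R$. For the lower bound, extend $e$ linearly to a segment $\bar e$ over a standard interval of length at most $4\tau$. If $e_\pm$ are the added pieces, then $R(e)\ge R(\bar e)-R(e_-)-R(e_+)$. ∎

Call $L$ *$K$-regular* if it satisfies (A1) and $|L-Q|\le K\tau^{1/4}w$, where $K\ge1$. Thus $L^b$ is $K_b$-regular. We use two deterministic consequences.

**(R1)** If $L(s,x;r,z)+L(r,z;t,y)\le L(e)+H$, then
$$|z-e(r)|\le C\big(K+H+w(e)\big)\min(r-s,t-r)^{1/2}.$$
Indeed, the excess in $Q$ is at least $|z-e(r)|^2/(2\min(r-s,t-r))$, and the other terms are at most $K(5w(e)+2|z-e(r)|)$.

**(R2)** On a dense set of times, the $K$-regular functions are equicontinuous on compact subsets of $\{s<t\}$, and their limits are $K$-regular.

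To move the endpoint $(t,y)$ by at most $d$, apply (A1) at a time close to $t-\sqrt d$. By (R1) the minimiser is within $Cd^{1/4}$ of $y$. Joining it to the new endpoint costs at most $Cd^{1/8}$ more. The other endpoint is symmetric. Property (A1) passes to limits by (R1).

### Sums along geodesics

Fix $\ell=2^{-k}$ and $N$ consecutive *slabs* $[i\ell,(i+1)\ell]$. A *chain* is a sequence of positions $z_0,\dots,z_N$ at the grid times. Its steps are segments $e_1,\dots,e_N$. It is *geodesic* if $\sum L(e_i)$ equals the action between its endpoints. Put $\Gamma_i=\lfloor z_i/\ell\rfloor$. The step $e_i$ lies in the box of the *grid frame* $b_i$ that joins $\ell\Gamma_{i-1}$ to $\ell\Gamma_i$.

**Lemma 2.4.** *Let $Y_b\ge0$ be indexed by grid frames, independent for different slabs, with $\mathbb Ee^{\lambda Y_b}\le2$. For given $\Gamma_0,\Gamma_N$ and $v\ge0$,*
$$\mathbb P\Big(\text{some geodesic chain has }\lambda\sum_iY_{b_i}\ge C_0N+2v\Big)\le e^{-N-v}.$$
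*Here $C_0$ depends only on the constant in (A3). The same holds for chains minimising $\sum(Q+W)(e_i)$ between their endpoints.*

*Proof.* Apply (R1) in the frame $b$ of duration $2\ell$ that joins $\ell\Gamma_{i-1}$ to $\ell\Gamma_{i+1}$. It gives $|\Delta_i|\le CK_b$, where $\Delta_i=\Gamma_{i+1}-2\Gamma_i+\Gamma_{i-1}$. For the second kind of chain the same bound follows from (6), by comparison with the straight segment.

These constraints are independent for even $i$, and also for odd $i$. So the probability $P_\Gamma$ that a given sequence $\Gamma$ occurs is at most $\prod_iCe^{-c|\Delta_i|}$. The $\Delta_i$ determine $\Gamma$, whence $\sum_\Gamma P_\Gamma^{1/2}\le C_1^N$. By the Cauchy–Schwarz and Markov inequalities, the required probability is at most
$$C_1^N\big(2^Ne^{-C_0N-2v}\big)^{1/2}.$$
Take $C_0$ large. ∎

Put $q=e^{-2C_0}$. Taking $\lambda=2C_0$ gives the following special case.

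**(P)** Suppose each grid frame is bad with probability at most $q$, independently for different slabs. Then, outside an event of probability $e^{-N}$, every geodesic chain with the given $\Gamma_0,\Gamma_N$ has more than $N/2$ good frames.

## 3. Uniqueness of the limit

In this section times are dyadic, except for $L^\varepsilon$. Convergence means locally uniform convergence in $(x,y)$ for each pair of times. Call a sequence $L_n'$ *admissible* if:

- **(B1)** For large $n$, $L'_n(s,\cdot\,;t,\cdot)$ is continuous and determined by $\xi$ on $[s,t]$. On $\mathbb T$ it is invariant under simultaneous integer shifts.
- **(B2)** $|L'_n(e;\xi+\partial_xV)-L'_n(e;\xi)|\le\int_s^t\operatorname{osc}V(r,\cdot)\,dr$ whenever $V$ is piecewise constant in time, smooth in space, and compactly supported (periodic, on $\mathbb T$).
- **(B3)** The sequence is tight, and every limit in law of $(\xi,L_n')$ is a random action with $W=W^0$.

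If $\varepsilon_n\to0$, then $L^{\varepsilon_n}$ is admissible by Proposition 2.2, Lemma 2.3 and (R2). Property (A3) passes to limits by Fatou's lemma and uniform integrability.

**Theorem 3.1.** *If $L'_n$ is admissible and $\varepsilon_n\to0$, then $L_n'-L^{\varepsilon_n}\to0$ in probability.*

*Proof.* Write $L_n=L^{\varepsilon_n}$ and $G_n=L_n'-L_n$. Pass to a subsequence along which $(\xi,L_n,L'_n)$ converges in law to $(\xi,L,L')$. The restrictions of this triple to non-overlapping time intervals are independent. We must show that $G=L'-L$ vanishes. By (A3), $\mathbb EG(e)=m(\tau)$ for some function $m$ with $m(1)=0$.

**Step 1: a deterministic bound.** Fix $e$ and a small $\ell=2^{-k}$. Along an $L$-geodesic chain, $G(e)\le\sum G(e_i)$. Along an $L'$-geodesic chain, $G(e)\ge\sum G(e_i)$. Apply Lemma 2.4 to
$$Y_b=\ell^{-1}\sup_{\text{box of }b}|G-m(\ell)|.$$
With probability tending to one as $\ell\to0$,
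$$|G(e)-\tau\,m(\ell)/\ell|\le C\tau .$$
Taking one fixed $e$ shows that $m(\ell)/\ell$ is bounded. Hence almost surely $|G(e)|\le C\tau(e)$ for all $e$. Let $C_*$ be the smallest constant such that almost surely
$$G(e)\le C_*\tau(e)\quad\text{for all }e .$$

Steps 2–5 prove that
$$m(\delta)/\delta\to C_*\qquad(\delta=2^{-k}\to0).\tag{9}$$
Suppose not. Then $m(\delta)\le(C_*-3\kappa)\delta$ for some $\kappa>0$ and a sequence of $\delta\to0$. We consider only these $\delta$.

**Step 2: cheap segments.** Let $b'$ be a frame of duration $\delta$. The variable $C_*-G(b')/\delta$ is bounded and has mean at least $3\kappa$. So it exceeds $2\kappa$ with probability bounded below. In the coordinates of $b'$, the function $G/\delta$ equals $L'^{\,b'}-L^{b'}$ plus a multiple of $\tau$. Lemma 2.3 and (R2) control its modulus of continuity in $(x,y)$.

Thus there are $p>0$ and $r\in(0,\frac18)$, independent of $\delta$ and $b'$, such that the following event has probability at least $p$ for all large $n$:

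> $G_n(e')<(C_*-\kappa)\delta$ for all $e'$ with the same times as $b'$ and endpoints within $r\delta$ of those of $b'$.

Here we used that the condition is open. When it holds, call $b'$ *cheap*.

**Step 3: good frames.** We choose constants in the following order. None of them depends on $\delta$ or $n$.

Let $M\ge4$ be a power of two with $(1-p)^{M-2}\le q/3$, and put $\ell=M\delta$. Let $K$ satisfy $\mathbb P(K_b>K)\le q/3$, where $K_b$ refers to $L_n$. Put
$$H=2M+10K+1,\qquad \eta=r/(4M).$$
Let $\theta\le1/(2M)$ satisfy $C(K+2H+3)\sqrt\theta\le\eta/2$, with $C$ from (R1).

Cut each grid frame $b$ of duration $\ell$ into $M$ equal pieces, and discard the first and the last. In the coordinates of $b$, a remaining piece is $b'=(t_1,0;t_2,0)$ with $t_2-t_1=1/M$. Place a potential well just before it and another just after it:
$$V(t,x)=-\frac H\theta\,\chi(x/\eta)\,\big(1_{[t_1-\theta,t_1]}+1_{[t_2,t_2+\theta]}\big)(t).$$
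Here $\chi$ is smooth and $1_{[-1,1]}\le\chi\le1_{[-2,2]}$. On $\mathbb T$ we periodise $V$ and identify frames that differ by an integer translation.

Let $f_{b,b'}$ be the shift of $\xi$ that adds $\partial_xV$ to the noise in the frame. By scale invariance, $\|f_{b,b'}\|_{L^2}$ does not depend on $\ell$. Choose $K'$ so that $\max_{b'}|\langle\xi,f_{b,b'}\rangle|\le K'$ with probability at least $1-q/3$.

Call $b$ *good* if this last bound holds, $K_b\le K$, and one of its $M-2$ pieces is cheap. The pieces occupy non-overlapping time intervals. So each $b$ is bad with probability at most $q$ for large $n$.

**Step 4: rerouting.** Fix $e$, and let $\gamma$ be the leftmost minimiser for $L_n(e)$. The *defect* of a path is its action minus the minimal action between its endpoints. A subpath has no larger defect.

Given $\zeta>0$, choose $K_0$ so that the event $\Omega_0$ that $L_n$ is $K_0$-regular has probability at least $1-\zeta$. On $\Omega_0$, two applications of (R1) show that paths of defect at most $1$ with the endpoints of $e$ are uniformly bounded, and move by at most $C(K_0,e)\sqrt\ell$ within a slab. In particular only finitely many frames matter, and we take $n$ large enough for all of them.

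Suppose that $\Omega_0$ holds, that $\gamma$ crosses a slab in the grid frame $b$, that $b$ is good, and that $b'$ is a cheap piece of $b$. Let $\hat\gamma$ be the leftmost minimiser for the noise $\xi+f_{b,b'}$.

*Claim. For small $\ell$ and large $n$, the path $\hat\gamma$ passes within $r\delta$ of both endpoints of $b'$ (on $\mathbb T$, of one translate of $b'$).*

Work in the coordinates of $b$, and measure actions in units of $\ell$. Up to a constant that is the same for all paths, the shift adds $\int V_n(t,\tilde\gamma(t))\,dt$ to the action of a path $\tilde\gamma$. Here $V_n$ is the mollification of $V$. For large $n$, each well of $V_n$ has full depth on $|x|\le\eta/2$ and vanishes for $|x|\ge3\eta$.

Inside the slab, replace $\gamma$ by the concatenation of minimisers through $(t_1-\theta,0)$, $(t_1,0)$, $(t_2,0)$ and $(t_2+\theta,0)$. By $K$-regularity, this raises the unshifted action by at most $2M+10K=H-1$. By (R1), the new path stays in $|x|\le\eta/2$ during both wells, so it gains $2H$. Its net gain is at least $H+1$.

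A path that misses one of the wells gains at most $H$. Therefore $\hat\gamma$ meets both: there are $s'\in[t_1-\theta,t_1]$ and $t'\in[t_2,t_2+\theta]$ with
$$|\hat\gamma(s')|,\ |\hat\gamma(t')|\le3\eta .$$
The unshifted defect of $\hat\gamma$ is at most $2H$, which is $2H\ell\le1$ in the original units. So on $\mathbb T$, for small $\ell$, the two wells it meets belong to the same translate. Now (R1) on $[s',t']$ gives $|\hat\gamma(t_1)|,|\hat\gamma(t_2)|\le4\eta=r/M$. This proves the claim.

The shift does not change the noise during $b'$. By (B1), $b'$ is still cheap after the shift.

**Step 5: counting.** Put $D_n=C_*\tau-G_n(e)$ and $D=C_*\tau-G(e)$. Cut $\gamma$ at the times $\delta\mathbb Z$. Call a step $e_i$ *counted* if $G_n(e_i)<(C_*-\kappa)\delta$, and let $S\le\tau/\delta$ be the number of counted steps.

We have $L_n(e)=\sum L_n(e_i)$. The inequalities $L'_n(e)\le\sum L_n'(e_i)$ and $G_n(e_i)\le C_*\delta$ hold up to errors that tend to zero in probability, because they hold in the limit for all chains and $\gamma$ is tight. Hence
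$$\kappa\delta S\le D_n+o_{\mathbb P}(1)\qquad(n\to\infty).\tag{10}$$

Fix $d>0$ and define two families of events.

- $\mathcal A(b,b')$: $\Omega_0$ holds, $D_n\le d$, $\gamma$ crosses in the good frame $b$, and $b'$ is the first cheap piece of $b$.
- $\mathcal E(b,b')$: $D_n\le d+4H\ell$, and the step of $\gamma$ during $b'$ is counted and has endpoints within $r\delta$ of those of $b'$ (or of a translate, on $\mathbb T$).

By Step 4 and (B2), the shift $f_{b,b'}$ maps $\mathcal A(b,b')$ into $\mathcal E(b,b')$. The Cameron–Martin formula gives
$$\mathbb P(\mathcal E(b,b'))\ge c\,\mathbb P(\mathcal A(b,b')),\qquad c=\exp\big(-K'-\tfrac12\|f_{b,b'}\|^2_{L^2}\big).$$
The constant $c$ does not depend on $e$, $d$, $\zeta$, $\ell$ or $n$.

Two distinct grid frames in one slab are at distance at least $\delta/2$ at one of the two ends of any time interval of length $\delta$. Since $r<\frac18$, the events $\mathcal E(b,b')$ for a given time interval of $b'$ are disjoint. Sum over all pairs $(b,b')$ and use (P):
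$$\mathbb E[S;\,D_n\le d+4H\ell]\ \ge\ \frac{c\,\tau}{2\ell}\Big(\mathbb P(D_n\le d)-\zeta-e^{-\tau/\ell}\Big).$$
Insert (10). Let $n\to\infty$, then $\ell=M\delta\to0$, then $\zeta\to0$. We obtain
$$d\;\mathbb P(D\le d)\ \ge\ \frac{c\kappa\tau}{2M}\,\mathbb P(D<d).$$
Apply this to values $d<c\kappa\tau/(2M)$ that are not atoms of $D$. It shows that $D\ge c\kappa\tau/(2M)$ almost surely. This holds for every $e$, which contradicts the minimality of $C_*$. So (9) holds.

**Step 6: conclusion.** By (9), the nonnegative variables $C_*-G(e)/\delta$ with $\tau(e)=\delta$ tend to zero in $L^1$, uniformly in $e$. By Lemma 2.3 and (R2), the bounded variables
$$Y_b=\sup_{\text{box of }b}(C_*-G/\delta)$$
tend to zero in probability, uniformly in $b$. So for every $\lambda$ we have $\mathbb Ee^{\lambda Y_b}\le2$ once $\delta$ is small.

Lemma 2.4 along $L'$-geodesic chains now gives $G(e)\ge(C_*-C_0/\lambda)\tau$ almost surely. Hence $G=C_*\tau$. Since $m(1)=0$, we conclude that $G=0$. ∎

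## 4. Proof of Theorem 1

Apply Theorem 3.1 to two mollified sequences, possibly with different mollifiers. It shows that $L^\varepsilon$ is Cauchy in probability at dyadic times, with a limit that does not depend on $\rho$. By (R2), the convergence is locally uniform for times in $[0,1]$. Stationarity in time, (A1) and (R1) extend it to all times.

The limit $\mathcal L$ is a random action. It satisfies (3) and inherits the symmetries of $L^\varepsilon$. The bound (6) localises the minimum that defines $h^\varepsilon$. It also shows that $h^\varepsilon(t)\to h_0$ in probability as $t\to0$, uniformly in $\varepsilon$. Hence $h^\varepsilon\to h$.

We record two further facts.

**Lemma 4.1 (kicks).** *Let $g$ be smooth and compactly supported (periodic, on a circle), and let $f_\theta=\theta^{-1}1_{[0,\theta]}(t)g'(x)$. The difference*
$$\mathcal L(0,x;1,y;\xi+f_\theta)-\mathcal L(0,x;1,y;\xi)$$
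*is bounded by $\operatorname{osc}g$. As $\theta\to0$ it tends to $g(x)-g(0)$ in probability, locally uniformly. The rate depends only on $\|g\|_{C^1}$, and not on the period.*

*Proof.* For $\varepsilon>0$, the minimisers before and after the shift both have unshifted defect at most $\operatorname{osc}g$. By (R1), both stay within $C(K+\operatorname{osc}g+w)\sqrt\theta$ of $x$ during $[0,\theta]$. Use each as a competitor in the other problem, and let $\varepsilon\to0$. ∎

We use this lemma, and its time reversal, together with the Cameron–Martin bound
$$\mathbb P(\mathcal A+f)\ge\mathbb P(\mathcal A)^2e^{-\|f\|_{L^2}^2}.\tag{11}$$

**Lemma 4.2.** *For fixed $e$ and $r$, the function $F(z)=\mathcal L(s,x;r,z)+\mathcal L(r,z;t,y)$ almost surely has a unique minimiser.*

*Proof.* The concave function $\lambda\mapsto\min_z\{F(z)-\lambda z\}$ is differentiable outside a countable set. Where it is differentiable, the minimiser is unique. Shear the noise by a tent function with its peak at time $r$. This shows that $F(z)-\lambda z$ has the law of a translate of $F$, up to a random additive constant. So the probability of uniqueness does not depend on $\lambda$, and Fubini's theorem finishes the proof. ∎

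It remains to prove the scaling relation on $\mathbb R$. Dilating the noise gives
$$\lambda^{-1}L^\varepsilon(\lambda e)\overset d=L^{\varepsilon/\lambda}(e)+\tau\,(c_{\varepsilon/\lambda}-c_\varepsilon).$$
Taking means, $c_{\varepsilon/\lambda}-c_\varepsilon$ converges to $\lambda^{-1}\mathbb E\mathcal L(0,0;\lambda,0)$. This limit is continuous and additive in $\log\lambda$, so it equals $-a_*\log\lambda$ for some $a_*$.

We always have $\mathcal L(0,0;2,0)\le\mathcal L(0,0;1,0)+\mathcal L(1,0;2,0)$. A large kick at time $1$ that favours $z=1$ over $z=0$ makes this inequality strict with positive probability. Taking means gives $a_*>0$. ∎

## 5. Proof of Theorem 2

**Lemma 5.1.** *Let $\delta_n\to0$ and $0\le T_n\le\delta_n$. Suppose that $L'_n$ satisfies (B1) and (B2). Suppose that it satisfies (A3) for $\tau\ge\delta_n$, uniformly in $n$, with $W=W^{\varepsilon_n}$ and $0\le\varepsilon_n\to0$. Suppose finally that, with $T=T_n$, $\tau_1=r-s$ and $\tau_2=t-r$,*
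$$e^{-L_n'(e)/T}=\Big(\frac{\tau}{2\pi T\tau_1\tau_2}\Big)^{1/2}\int e^{-[L'_n(s,x;r,z)+L_n'(r,z;t,y)]/T}dz,\tag{12}$$
*which for $T=0$ means (A1). Then $L'_n$ is admissible.*

*Proof.* For fixed times, the first paragraph of the proof of Lemma 2.3 gives
$$|L_n'-Q-a_n(\tau)|\le K\tau^{1/4}w,\qquad\|K\|_*\le C .\tag{13}$$
Insert this in (12). First, we get $|a_n(\tau_1+\tau_2)-a_n(\tau_1)-a_n(\tau_2)|\le C$. Since $a_n(1)=0$, $a_n(\tau)$ is bounded in $n$ for each dyadic $\tau$. Second, all but a fraction $o(1)$ of the integral comes from
$$|z-e(r)|\le C(K+w)\min(\tau_1,\tau_2)^{1/2}.$$

Take $r=t-\delta$ with $\delta$ dyadic, and compare the integrands for $y$ and $y'$ on this range. For $|y-y'|\le\delta$ and bounded $x,y$ we obtain
$$|L'_n(s,x;t,y)-L'_n(s,x;t,y')|\le T\log2+CK\delta^{1/4}.$$
The same bound holds in $x$. Letting $n\to\infty$ and then $\delta\to0$ proves tightness. In any limit, Laplace's method turns (12) into (A1). Properties (A2) and (A3) pass to the limit as before. ∎

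**Proof of (a).** Let $T=2\nu$ and $\varepsilon>0$. Let $E_e$ be expectation over the Brownian bridge between the endpoints of $e$, with variance parameter $T$. Put
$$L'(e)=Q(e)-T\log E_e\,e^{-W^\varepsilon(\gamma)/T}-c\tau ,$$
with $c$ chosen so that $\mathbb EL'(0,0;1,0)=0$. Write $\langle\cdot\rangle_e$ for the corresponding Gibbs average.

The kernel $(2\pi T\tau)^{-1/2}e^{-L'/T}$ is the fundamental solution of the linear Cole–Hopf equation, so (12) holds. Properties (B1) and (B2) are immediate. By the Karlin–McGregor theorem [KM], $L'$ satisfies (3). Consequently the one-time marginals of $\langle\cdot\rangle_e$ are stochastically increasing in the endpoints.

For $\tau\ge T$, rescaling reduces (A3) to $\tau=1$ and $T\le1$. The proof of Proposition 2.2 then applies with these changes.

- In (4), replace $W(\gamma_e;\xi')$ by $\langle W(\gamma;\xi')\rangle_e$.
- In Step 2, use $X_p=\sup_r\|\langle|\gamma(r)|\rangle\|_p$. By the Cameron–Martin formula for the bridge, the right side of (5) equals $T\log\langle e^{\pm\gamma(r)/T}\rangle$, where $F(\varphi)$ is again the value for the sheared noise. By Jensen's inequality, $\langle|\gamma(r)|\rangle$ is at most $\log2$ plus the larger of these two quantities. They have all moments, so $X_p<\infty$.
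- In Step 3, couple the marginals monotonically at each time. The increments then have variance at most $|\int\langle\gamma\rangle_e-\int\langle\gamma\rangle_{e'}|$.

By Lemma 5.1 and Theorem 3.1, $L'\to\mathcal L$ at dyadic times as $(\nu,\varepsilon)\to(0,0)$ in any manner. The Cole–Hopf formula, (13) and Laplace's method give convergence of the solutions at dyadic $t\le1$. Iteration gives all dyadic $t$.

For general $t$, take a dyadic $t'<t$ close to $t$. Then (13) on $[t',t]$ shows that the solutions at $t$ and $t'$ are close in $\mathcal X$, in probability and uniformly for small $\nu$ and $\varepsilon$.

Finally, for fixed $\nu$ the mild solution depends continuously on the stochastic convolution, as in [DDT]. So it is the limit of the mollified solutions. Choose $\varepsilon=\varepsilon(\nu)$ small enough. ∎

**Proof of (b).** Let $\delta=2^{-n}$. For times in $\delta\mathbb Z$, let $P(e)$ be the minimum of $\sum(Q+W^0)(e_i)$ over chains with $N=\tau/\delta$ steps. Put $L_n'=P-\tau\,\mathbb EE_n$. It satisfies (A1), (B1) and (B2). By shear invariance, $\mathbb E(P-Q)$ depends only on $\tau$.

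Write $\mathcal L=Q+W^0+R$. Then $\mathcal L(e)$ is the minimum of $\sum(Q+W^0+R)(e_i)$ over the same chains. Therefore
$$|P(e)+Na(\delta)-\mathcal L(e)|\le\delta\max\sum_iY_{b_i},\qquad Y_b=\delta^{-1}\sup_{\text{box of }b}|R-a(\delta)|,$$
where the maximum is over the two minimising chains. Apply Lemma 2.4, with a union bound over the $O(N^2)$ pairs $(\Gamma_0,\Gamma_N)$ in a box. The supremum of the right side over the box has $\|\cdot\|_*$ norm at most $C\tau$.

So $L_n'$ inherits (A3) from $\mathcal L$. Lemma 5.1 and Theorem 3.1 give $L_n'\to\mathcal L$. By Lemma 4.2 the minimisers converge at each dyadic time. Lemma 2.3 and (R1) on the grid give them a uniform modulus of continuity. ∎

## 6. Proof of Theorem 3

We first prove that geodesics coalesce. For $r<t$, let $\gamma^{t,y}(r)$ be the smallest minimiser of $z\mapsto\mathcal L(0,0;r,z)+\mathcal L(r,z;t,y)$, and put $\gamma^{t,y}(t)=y$. By (3), it is nondecreasing in $y$. By this monotonicity and (A1), the restriction of $\gamma^{t,y}$ to $[0,t']$ is $\gamma^{t',y'}$, where $y'=\gamma^{t,y}(t')$.

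**Lemma 6.1.** *Almost surely the set $\{\gamma^{1,y}(\frac12):|y|\le1\}$ is finite.*

*Proof.* By (R1) it suffices to consider geodesics that stay in $[-M,M]$, for a fixed $M\ge1$. Call the dyadic intervals of length $4^{-k_1}$ *colours*. For a colour $I$ and $t>\frac12$ put
$$F_I(t)=\{y:\ \gamma^{t,y}(\tfrac12)\in I,\ \sup|\gamma^{t,y}|\le M\}.$$
These are disjoint intervals in $[-M,M]$, determined by the noise up to time $t$. A colour is *alive* if $F_I(t)\neq\emptyset$. A dead colour stays dead.

For $k\ge3$, *stage $k$* is the time interval $[\frac12+2^{-k},\frac12+2^{-k+1}]$. Divide it into $N=2^k$ slabs of length $\ell=4^{-k}$. Fix $K$ with $\mathbb P(K_b>K)\le q$. Say that $I$ has a *trial* at an interior grid time $t$ if both of the following hold:

- $F_I(t-\ell)$ and $F_I(t)$ have length at most $\ell$;
- some $\gamma^{t,y}$ with $y\in F_I(t)$ crosses $[t-\ell,t]$ in a grid frame $b$ with $K_b\le K$.

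*A trial kills $I$ by time $t+\ell$ with conditional probability at least $p>0$, independent of $\ell$.* To prove this, choose such a $b$, and let $b'$ be its straight continuation over the next slab. In the coordinates of $b$, both $F_I(t-\ell)$ and $F_I(t)$ lie in $[-2,2]$. For $|x|,|z|\le2$, regularity gives
$$\mathcal L^b(0,x;1,\pm4)\le\mathcal L^b(0,x;1,z)+K',$$
where $K'$ depends only on $K$. Consider the event that, for both signs,
$$\mathcal L^{b'}(0,\pm4;1,0)<\mathcal L^{b'}(0,z;1,0)-K'\qquad\text{for all }|z|\le2 .$$
It is independent of the past. Apply Lemma 4.1 with $g=0$ on $[-2,2]$ and $g(\pm4)$ very negative, and then (11). This shows that the event has probability at least some $p>0$.

By (3), the inequality with $+4$ persists when the final point $0$ is replaced by any $y\ge0$. The one with $-4$ persists for any $y\le0$. So on this event no geodesic through such $x$ and $z$ continues to time $t+\ell$, and $I$ dies.

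Now we count trials. At each grid time at most $2M/\ell$ of the intervals $F_I$ are longer than $\ell$. So at most $32M/\ell$ colours have a long interval at an end of $N/8$ or more slabs. By (P), outside an event of probability $CM^2\ell^{-2}e^{-N}$, every geodesic in $[-M,M]$ has $K_b\le K$ in more than $N/2$ slabs. In that case every other surviving colour has survived at least $N/4$ trials. For a given colour, this has conditional probability at most $(1-p)^{N/4}$.

Suppose that at most $32M4^{k+1}$ colours are alive at the start of stage $k$. Then at most $32M4^k$ are alive at its end, outside an event of probability $C_M16^ke^{-c2^k}$.

Run the stages $k_1,k_1-1,\dots,k_0$. At most $32M4^{k_0}$ colours are alive at time $1$, except with probability $C_M\sum_{k\ge k_0}16^ke^{-c2^k}$. Let $k_1\to\infty$, and then $k_0\to\infty$. ∎

Say that a function of $(x,y)$ *splits* on a set if it has the form $F_1(x)+F_2(y)$ there.

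**Local splitting.** Let $z_0$ be the minimiser at time $\frac12$ for $\mathcal L(0,0;1,0)$, which is unique by Lemma 4.2. Then $\gamma^{1,y}(\frac12)\to z_0$ as $y\to0$. By Lemma 6.1, $z_0$ is a minimiser for the endpoints $(0,y)$ whenever $|y|\le d$, for some random $d>0$. By time reversal, we may assume the same for the endpoints $(x,0)$ with $|x|\le d$.

Let $x\in[0,d]$ and $y\in[-d,0]$. By (3), comparison with $(0,y)$ shows that no $z<z_0$ is better than $z_0$. Comparison with $(x,0)$ shows the same for $z>z_0$. So $\mathcal L(0,\cdot\,;1,\cdot)$ splits on $[0,d]\times[-d,0]$. By shear invariance the same holds near $(0,k)$, for each $k\in\mathbb Z$.

The dynamics on the circle is given by
$$\mathcal L_{\mathbb T}(s,x;t,y)=\min_{k\in\mathbb Z}\mathcal L(s,x;t,y+k).$$
On a small rectangle, $\mathcal L_{\mathbb T}(0,\cdot\,;1,\cdot)$ is thus a minimum of finitely many continuous split functions. One of them attains the minimum on a set with nonempty interior. By countability, there are deterministic arcs $I,J$ and a constant $H$ such that, with positive probability, $\mathcal L_{\mathbb T}(0,\cdot\,;1,\cdot)$ splits on $I\times J$ and has oscillation at most $H$ on $\mathbb T^2$.

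**Global splitting.** Fix interior points $z_I\in I$ and $z_J\in J$. Apply Lemma 4.1 and (11) with deep wells supported in $I$ and in $J$. Each of the following events has positive probability:
$$\mathcal L_{\mathbb T}(-1,x;0,z_I)<\mathcal L_{\mathbb T}(-1,x;0,z)-H\quad\text{for all }x\text{ and all }z\notin I,$$
$$\mathcal L_{\mathbb T}(1,z_J;2,y)<\mathcal L_{\mathbb T}(1,z;2,y)-H\quad\text{for all }y\text{ and all }z\notin J.$$
The three events, on $[-1,0]$, $[0,1]$ and $[1,2]$, are independent. On their intersection, every minimiser from time $-1$ to time $2$ is in $I$ at time $0$ and in $J$ at time $1$. Therefore $\mathcal L_{\mathbb T}(-1,\cdot\,;2,\cdot)$ splits on all of $\mathbb T^2$, and $u(2)$ does not depend on $u(-1)$.

Such an event occurs independently, with a fixed positive probability, in each of a sequence of consecutive time intervals of length $3$. This gives $\sigma$. Almost surely one of these events occurs before any given time, which defines a stationary solution. Let $\mu$ be its law. The coupling inequality gives the total variation bound and the uniqueness of $\mu$.

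**Support.** By the time reversal of Lemma 4.1, a short kick just before time $1$ changes $u(1)$ by approximately $g'$, uniformly in $u(0)$. By (11), the support of $\mu$ is invariant under adding $g'$, for every smooth periodic $g$. So it is all of $\mathcal X$.

**Tails.** For $\tau\le1$ and every datum,
$$\|u(1)\|\le O_\tau:=\operatorname{osc}\mathcal L_{\mathbb T}(1-\tau,\cdot\,;1,\cdot).$$
Regularity gives
$$O_\tau\le C(\tau^{-1}+K^2),\tag{14}$$
so $\mathbb EO_\tau\le C_1/\tau$. A shift $f$ changes $O_\tau$ by at most
$$2\int_{1-\tau}^1\|f(r)\|_{L^1(\mathbb T)}\,dr\le2\sqrt\tau\,\|f\|_{L^2}.$$
Gaussian concentration, applied for $\varepsilon>0$ and passed to the limit, gives $\mathbb P(O_\tau>C_1/\tau+H)\le e^{-H^2/(8\tau)}$. Taking $\tau=C_1/H$ gives the tail bound.

A nonzero continuous linear functional is nondegenerate under $\mu$, because the support is full. Its tails are lighter than Gaussian, so it is not Gaussian. ∎

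## 7. Proof of Theorem 4

We recall the standard theory for $\varepsilon>0$ and Lipschitz $h_0$. With $B$ as in Section 2, the equation
$$\partial_th+\tfrac12(\partial_xh)^2=-\nu\Lambda^\alpha h+\partial_tB-c_\varepsilon$$
is read as an equation for $h-B$. It has a unique viscosity solution, which is Lipschitz in $x$ on bounded time intervals [DI]. Its derivative is the entropy solution [Al].

Since $\alpha<1$, the function $V=-\nu\Lambda^\alpha h$ is continuous. The Lax–Oleinik formula with source $V$ gives
$$h(t,y)=\min_{\gamma(t)=y}\Big\{h(s,\gamma(s))+A^\varepsilon(\gamma)+\int_s^tV(r,\gamma(r))\,dr\Big\}.\tag{15}$$
The solution map contracts the supremum norm, which extends it to continuous data.

Fix $\beta\in(\max(\alpha,\frac12),1)$. Let $K$ be the constant of Lemma 2.3 for $L^\varepsilon$ on $[0,1]$. Let $Z(t)$ be the $C^\beta$ seminorm of $h(t)$, so that $\|V(t)\|_\infty\le C\nu Z(t)$. Constants may now depend on $\alpha$, $\beta$ and $\nu$.

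**Lemma 7.1.** *For $\nu\ge0$ and $0<t\le1$,*
$$Z(t)\le CK^2t^{-2},\qquad Z(t)\le C(K^2+\operatorname{Lip}h_0).$$

*Proof.* Let $0<d\le\tau\le t$ and $y\in[0,1]$. Put $\mathcal V=\sup_{[t-\tau,t]}\operatorname{osc}V$. Let $z$ be the starting point of a minimiser in (15) with $s=t-d$. Comparison with the translate of $z$ in $[0,1]$ gives $|z-y|\le C(K+\tau\sqrt{\mathcal V})$. Hence
$$K(1+|z|+|y|)\le C(K^2+\tau^2\mathcal V).$$

Use the $L^\varepsilon$-minimisers from $(s,z)$ to $(t,y\pm d)$ as competitors in (15). By (7),
$$h(t,y+d)+h(t,y-d)-2h(t,y)\le Ud^\beta,\qquad U=C(K^2+\tau^{1-\beta}\mathcal V).$$
Let $\omega(d)=\sup_y|h(t,y+d)-h(t,y)|$. Applying the last inequality at the points $y\pm d$ gives
$$\omega(d)\le\tfrac12\omega(2d)+\tfrac12Ud^\beta\qquad(d\le\tau).$$
Since $2^{\beta-1}<1$ and $Z(t)<\infty$, it follows that
$$Z(t)\le CU+\sup_{d\ge\tau}\omega(d)d^{-\beta}.\tag{16}$$

The bound (14) holds for $L^\varepsilon$ as well. With (15) it gives $\operatorname{osc}h(t)\le C(\tau^{-1}+K^2)+\tau\mathcal V$. So
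$$Z(t)\le CK^2\tau^{-2}+C\nu\,\tau^{1-\beta}\sup_{[t-\tau,t]}Z .$$
Take $\tau=ct$ with $c$ small, multiply by $t^2$, and take the supremum over $t$. The last term is absorbed, which proves the first bound.

For the second bound take $\tau=t$. For $d\in[t,1]$, translate both endpoints of a minimiser on $[0,t]$ by $\pm d$. Then (7) gives $\omega(d)\le(\operatorname{Lip}h_0+CU)d^\beta$. Insert this in (16). For $t\le t_0$, with $t_0$ small and deterministic, the term containing $\mathcal V$ is absorbed. For $t\ge t_0$ use the first bound. ∎

**Convergence.** Fix a Lipschitz datum, and work on the event $K\le K_0$. All estimates below are uniform in $\varepsilon$.

By Lemma 7.1, $\operatorname{osc}h$ and $V$ are bounded. By (6) and (R1), the minimisers in (15) over a time $\delta$ stay within $C\sqrt\delta$ of $y$. The same is true when $V$ is omitted from (15). It follows that $h$ is uniformly continuous in time. By interpolation with the $C^\beta$ bound, $V$ is uniformly continuous in $(t,x)$. Therefore
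$$(1+\delta\nu\Lambda^\alpha)h(t+\delta,y)=\min_z\{h(t,z)+L^\varepsilon(t,z;t+\delta,y)\}+o(\delta).\tag{17}$$

Let $\phi=h^\varepsilon-h^{\varepsilon'}$, where the two mollifiers may differ and both regularity constants are at most $K_0$. We have $\Lambda^\alpha\phi\ge0$ at a maximum of $\phi$, and $\Lambda^\alpha\phi\le0$ at a minimum. Subtracting the two versions of (17) gives
$$\|\phi(t+\delta)\|_\infty\le\|\phi(t)\|_\infty+\sup_{|z|,|y|\le C}|L^\varepsilon-L^{\varepsilon'}|(t,z;t+\delta,y)+o(\delta).$$
Sum over the $1/\delta$ steps. Let $\varepsilon,\varepsilon'\to0$ using Theorem 1, then $\delta\to0$, then $K_0\to\infty$. This shows that $h^\varepsilon$ is Cauchy in probability in $C([0,1]\times\mathbb T)$, with a limit that does not depend on $\rho$.

Contraction extends the convergence to all continuous data, and iteration extends it to all times. The limiting solution maps are $1$-Lipschitz. They compose, and they are stationary and independent over non-overlapping time intervals. So the limit is a Markov process.

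By Lemma 7.1 and Fatou's lemma, $\sup_{h_0}\sup_{t\le1}t^2Z(t)$ has all moments in the limit, for every $\beta<1$. This proves the regularity statement, including the case $\nu=0$.

**Ergodicity.** On $\mathbb T$ we have $\Lambda^\alpha\phi(x)=\int_{\mathbb T}(\phi(x)-\phi(z))k(x-z)\,dz$, with $k\ge c_\alpha>0$. Hence
$$\Lambda^\alpha\phi(x_{\max})-\Lambda^\alpha\phi(x_{\min})\ge c_\alpha\operatorname{osc}\phi .$$
Let $\phi$ now be the difference of two solutions with the same $\varepsilon$ and different Lipschitz data. Then (17) gives
$$(1+c_\alpha\nu\delta)\operatorname{osc}\phi(t+\delta)\le\operatorname{osc}\phi(t)+o(\delta).$$
Letting $\delta\to0$, and then using density and $\varepsilon\to0$, we find that any two solutions satisfy
$$\|u(t)-\tilde u(t)\|\le e^{-c_\alpha\nu(t-s)}\|u(s)-\tilde u(s)\|\qquad(s\le t).$$
Since $\sup_{u_0}\|u(1)\|$ has all moments, solutions started at time $-n$ converge as $n\to\infty$ to a stationary solution $u_*$. The last inequality with $s=1$ gives the stated bound, and with it the uniqueness of the invariant measure. ∎
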